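# The Martin boundary of reductive groups over local fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the full Martin compactification of every irreducible random walk with continuous compactly supported density on a non-amenable reductive group over a local field, at every spectral parameter. No symmetry or isotropy is assumed. The result covers all irreducible invariant finite range walks on Bruhat–Tits buildings and all left-invariant Riemannian metrics on semisimple Lie groups with finite centre. The known identification with the maximal Satake compactification fails without isotropy. What is independent of the walk is a two-sided Martin compactification. For split adjoint groups, at the spectral radius, it is the wonderful compactification of De Concini and Procesi.

## 1. Introduction

### 1.1 Previous results

Werner [We] constructed analogues for Bruhat–Tits buildings of the Satake compactifications of symmetric spaces. The largest is the polyhedral, or maximal Satake, compactification. A main theme of the subject, going back to Furstenberg and to Guivarc'h, Ji and Taylor, is that such compactifications should describe the potential theory of the group, as the sphere at infinity does for $\mathbb Z^d$ in the Ney–Spitzer theorem [NS]. The best known results in higher rank are these.

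* Guivarc'h, Ji and Taylor [GJT], using estimates of Anker and Ji [AJ], determined the Martin compactifications of the Laplacian of a symmetric space $G/K$. They also treated bi-$K$-invariant walks at the spectral radius.
* Rémy and Trojan [RT], using Trojan's asymptotics [T], determined the Martin compactifications of isotropic finite range walks on the good vertices of an affine building.

In both cases the answer is the maximal Satake compactification at the spectral radius, and its join with the visual compactification otherwise. The estimates rest on the spherical Fourier transform, hence on isotropy.

Without isotropy, the description of the *minimal* harmonic functions goes back to Furstenberg [F]. Rank one is accessible by hyperbolic methods [A, Go], and certain product chains were studied in [PW]. To my knowledge, the full Martin boundary of a general walk was not known for any simple group of higher rank. We determine it here.

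### 1.2 Setting

Let $G=\mathbf G(\mathbb F)$, where $\mathbb F$ is any local field and $\mathbf G$ is connected reductive of positive semisimple $\mathbb F$-rank. The proofs apply verbatim to finite products of such groups and to noncompact connected semisimple Lie groups with finite centre.

We use the following notation.

* $A$ is a maximal split torus, $Z$ is its centralizer, and $P=ZU$ is a minimal parabolic subgroup. The flag variety is $B=G/P$, with base point $b_0$.
* $\mathfrak a=X_*(A)\otimes\mathbb R$ is identified with its dual by a scalar product invariant under the Weyl group $W$. The map $\omega:Z\to\mathfrak a$ is defined by $\langle\chi,\omega z\rangle=\log|\chi(z)|$ for rational characters $\chi$ of $Z$.
* $\Pi$ is the set of simple roots, $\mathfrak a^+$ is the closed chamber, and $Z^+=\omega^{-1}(\mathfrak a^+)$. The longest element of $W$ is $w_0$, and $\iota=-w_0$.
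* Conjugation by $z\in Z$ multiplies Haar measure on $U$ by $e^{2\langle\rho,\omega z\rangle}$.
* $K$ is a maximal compact subgroup adapted to $A$. In the non-Archimedean case it is the stabilizer of a special point of the extended apartment.
* For $I\subset\Pi$, the standard and opposite parabolics are $P_I=L_IU_I$ and $P_I^-=L_IU_I^-$. The split centre of $L_I$ is $A_I$, and $K_I=K\cap L_I$. The Weyl group of $L_I$ is $W_I$, with longest element $w_I$.
* $B_I=L_Ib_0$ and $B_I^-=L_Iw_0b_0$ are two copies of the flag variety of $L_I$, identified by $j(\ell b_0)=\ell w_Iw_0b_0$. The $K_I$-invariant probability on $B_I$ is $m_I$, and $m=m_\Pi$.

The state space is $X=G\times E$, where $E$ is a compact metric space with a finite measure of full support. The group acts on the first factor, and $o=(1,e_0)$ is a base point. We fix a continuous $G$-invariant kernel $p\ge0$ on $X\times X$ whose support is compact modulo $G$. We assume irreducibility: its iterates satisfy $\sum_np_n>0$ everywhere.

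When $E$ is a point, this is a random walk on $G$. The general case includes such kernels on any proper cocompact $G$-space $Y$ with an invariant measure of full support, for instance the vertices or chambers of a building. Indeed, choose $0\le c\in C_c(Y)$ with $\int_Gc(g^{-1}y)\,dg=1$, and give $E=\operatorname{supp}c$ the measure $c\,dy$. Then $(g,e)\mapsto ge$ is proper and measure preserving, so kernels and Green functions pull back.

For $t>0$ put
$$Q_n=t^{-n}p_n,\qquad \mathcal G=\sum_{n\ge1}Q_n,\qquad \mathcal K_y=\frac{\mathcal G(\cdot,y)}{\mathcal G(o,y)}.$$
Let $Q$ be the operator with kernel $Q_1$. *Harmonic* means finite, nonnegative and fixed by $Q$. A nonzero harmonic function is *minimal* if it dominates only its own multiples. The *Martin boundary* is the set of locally uniform limits of $\mathcal K_y$ as $y\to\infty$.

For each $s\in\mathfrak a$ there are a unique $\lambda(s)>0$ and a unique positive $\psi_s\in C(B\times E)$ of integral one such that the functions
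$$h_{s,b}(g,e)=e^{\langle\rho+s,\beta_b(g)\rangle}\psi_s(g^{-1}b,e),\qquad b\in B,$$
are eigenfunctions of $p$ with eigenvalue $\lambda(s)$. Here $\beta_b$ is the Iwasawa cocycle of §2. The function $\lambda$ has a unique minimum $t_0=\lambda(s_0)$.

For $t\ge t_0$ put
$$N(v)=\max\{\langle s,v\rangle:\lambda(s)\le t\}.$$
For a unit vector $v=\theta$ the maximum is attained at a unique point $s(\theta)$. If $t=t_0$, then $s(\theta)=s_0$ for all $\theta$. These assertions are proved in §3.

A check, as in $\check h_{s,b}$, refers to the transposed kernel $\check p(x,y)=p(y,x)$. Define
$$\Phi_{I,s}(x,y)=\int_{B_I}h_{s,b}(x)\,\check h_{\iota s,\,jb}(y)\,dm_I(b).$$

### 1.3 Results

Call a sequence in $G$ *fundamental of type* $(I,\theta,g,g')$ if it has the form $\gamma_n=g_na_n(g_n')^{-1}$, where
$$g_n\to g,\quad g_n'\to g',\quad a_n\in A_I,\quad a_n\to\infty,\quad \frac{\omega a_n}{|\omega a_n|}\to\theta,\quad \langle\alpha,\omega a_n\rangle\to+\infty\ \ (\alpha\in\Pi\setminus I).$$
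Every sequence tending to infinity has a fundamental subsequence. This follows from the Cartan decomposition, since $\omega$ is proper and $\omega(A_I)$ is cocompact in $I^\perp$. Every unit vector $\theta\in\mathfrak a^+\cap I^\perp$ occurs.

**Theorem A.** *The Green function is finite exactly when $t\ge t_0$. For such $t$, let $(\gamma_n)$ be fundamental of type $(I,\theta,g,g')$, and put $s=s(\theta)$. Then, locally uniformly on $X\times X$,*
$$\boxed{\ \frac{\mathcal G(x,\gamma_ny)}{\mathcal G(o,\gamma_no)}\longrightarrow\frac{\Phi_{I,s}(g^{-1}x,\,g'^{-1}y)}{\Phi_{I,s}(g^{-1}o,\,g'^{-1}o)}\ }$$

**Theorem B.** *The Martin boundary consists exactly of the functions*
$$x\mapsto\frac{\Phi_{I,s}(g^{-1}x,y)}{\Phi_{I,s}(g^{-1}o,y)},$$
*where $g\in G$, $y\in X$, $I\subset\Pi$, and $s=s(\theta)$ for a unit vector $\theta\in\mathfrak a^+\cap I^\perp$. Such a function is minimal if and only if $I=\emptyset$.*

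*The data $(I,s,g,y)$ and $(I_1,s_1,g_1,y_1)$ give the same point if and only if $I=I_1$, $s=s_1$, $g^{-1}g_1=u\ell\in U_IL_I$, and the functions $b\mapsto\check h_{\iota s,b}(y)$ and $b\mapsto\check h_{\iota s,b}(\ell y_1)$ are proportional on $B_I^-$.*

The *two-sided Martin compactification* is the smallest compactification of $G$ to which all the functions $\gamma\mapsto\mathcal G(x,\gamma y)/\mathcal G(o,\gamma o)$ extend continuously.

**Theorem C.** *Let $G$ be semisimple.*

1. *The two-sided Martin compactification depends only on $G$ and on whether $t=t_0$ or $t>t_0$. If $\mathbf G$ is split and adjoint, then for $t=t_0$ it is the wonderful compactification $\overline{\mathbf G}(\mathbb F)$. For $t>t_0$ it is the closure of the graph of the Cartan projection in $\overline{\mathbf G}(\mathbb F)\times\overline{\mathfrak a^+}$, where $\overline{\mathfrak a^+}$ is the visual compactification.*
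2. *Put $\mathcal G^\natural(x,\gamma K)=\int_K\mathcal G(x,\gamma ko)\,dk$. For $t=t_0$, the compactification of $G/K$ defined by the functions $\mathcal G^\natural(x,\cdot)/\mathcal G^\natural(o,\cdot)$ is its closure in the maximal Satake compactification. For $t>t_0$ it is the join of that closure with the visual compactification.*

For isotropic walks $\mathcal G^\natural=\mathcal G$, so part 2 recovers the known answer. Without the average over $K$ it is false (§7).

**Corollary D.** *Let $G$ be a Lie group as above, acting properly, cocompactly and isometrically on a connected Riemannian manifold $Y$. Let $\zeta_0$ be the bottom of the spectrum of $-\Delta$. For every $\zeta\le\zeta_0$, the limit formula of Theorem A and the description in Theorem B hold for the Green function of $-\Delta-\zeta$, with the functions $h,\check h$ specified in §6. The case $t=t_0$ corresponds to $\zeta=\zeta_0$.*

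Our hypotheses exclude singular measures, such as measures on lattices, and the exotic buildings allowed in [RT].

### 1.4 Method

We use no sharp Green function asymptotics. We estimate $\log\mathcal G$ up to $O(R^{2/3})$ at distance $R$. This suffices to show that last-exit points from successive dyadic balls change direction by summable amounts, even along walls (§4). Invariance properties of the limit then determine it (§5).

Ignatiouk-Robert [I] used logarithmic asymptotics to find Martin boundaries in $\mathbb Z^d$. Summing angular errors over scales is an idea from first-passage percolation [N]. The unipotent invariance of limit functions is used in [GJT].

## 2. Standard facts

For the following facts see [BQ, Ch. 8], together with [Kn, Ch. VII] in the Archimedean case and [M, Wa] otherwise. The constants $c,C>0$ may change from line to line.

**(G1) Decompositions.** We have $G=KZ^+K=UZK$. The formulas
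$$\kappa(kzk')=\omega z\quad(z\in Z^+),\qquad \beta_{kb_0}(kuzk')=\omega z\quad(u\in U,\ z\in Z)$$
define continuous maps. The function $|g|=|\kappa(g)|$ is proper, and
$$\kappa(g^{-1})=\iota\kappa(g),\qquad|\kappa(gg')-\kappa(g)|\le|g'|,\qquad\beta_b(gg')=\beta_b(g)+\beta_{g^{-1}b}(g').$$
The homomorphism $\omega$ is proper with cocompact image. For $g\in P$, the set $\{z^{-1}gz:z\in Z^+\}$ is bounded.

**(G2) Spherical functions.** We have $(dg_*m/dm)(b)=e^{2\langle\rho,\beta_b(g)\rangle}$. The functions $\varphi_s(g)=\int e^{\langle\rho+s,\beta_b(g)\rangle}dm(b)$ satisfy
$$\varphi_{ws}=\varphi_s,\qquad\varphi_s(g^{-1})=\varphi_{-s}(g),\qquad\varphi_0(g)\le C(1+|g|)^Ce^{-\langle\rho,\kappa(g)\rangle}.$$
The set $\{g:|\kappa(g)-v|\le1\}$ has Haar measure at most $Ce^{2\langle\rho,v\rangle}$.

**(G3) Contraction.** The vector $\kappa(g)-\beta_b(g)$ is a nonnegative combination of simple roots. For each $\alpha\in\Pi$ there are a positive multiple $\chi_\alpha$ of the fundamental weight and a continuous pseudometric $d_\alpha$ on $B$ such that, for $g=kzk'$ with $z\in Z^+$,
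$$d_\alpha(b,kb_0)\le C\exp\big(\langle\chi_\alpha,\kappa(g)-\beta_b(g)\rangle-\langle\alpha,\kappa(g)\rangle\big).$$
Two flags have the same image in $G/P_I$ if and only if their $d_\alpha$-distance vanishes for all $\alpha\notin I$.

Here $d_\alpha$ is the projective distance in the proximal representation attached to $\alpha$. The inequality holds because $g$ expands the line of $g^{-1}b$ by $e^{\langle\chi_\alpha,\beta_b(g)\rangle}$, while $z$ has norm at most $Ce^{\langle\chi_\alpha-\alpha,\omega z\rangle}$ on the sum of the non-highest weight spaces.

**(G4) Levi subgroups.** These facts also hold for $(L_I,K_I,B_I,m_I)$, with the same $\beta$ and with the corresponding vector $\rho_I$. The vector $\rho-\rho_I$ is $W_I$-invariant. If $\tau$ is $W_I$-invariant and $\ell\in L_I$, then $\langle\tau,\beta_b(\ell)\rangle$ is independent of $b\in B_I$. Multiplication identifies $U_I\times L_I\times U_I^-$ with an open subset of $G$.

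**(G5) Intertwining integrals.** Let $\alpha\in\Pi$ with $\langle s,\alpha\rangle>0$, and let $n_\alpha\in K$ represent the reflection $r_\alpha$. Suppose that $f$ is continuous and $f(zug)=e^{\langle\rho+s,\omega z\rangle}f(g)$ for $z\in Z$, $u\in U$. Then $\int_{U\cap L_{\{\alpha\}}}f(n_\alpha ug)\,du$ converges and satisfies the same rule with $r_\alpha s$ in place of $s$.

Choose a Borel map $\xi:G\to B$ such that $\xi(g)=kb_0$ for some Cartan decomposition $g=kzk'$. Thus $\beta_{\xi(g)}(g)=\kappa(g)$. We extend $\kappa,\beta_b,\xi,|\cdot|$ to $X$ through the first coordinate, and put
$$\hat x=\kappa(x)/|x|,\qquad d((g,e),(g',e'))=|g^{-1}g'|.$$
Fix $r$ such that $p(x,y)=0$ when $d(x,y)>r$.

## 3. Harmonic functions

Everything in this section also applies to $\check p$.

**Lemma 1 (Harnack).** *Let $\Omega\subset X$ be compact. There are a constant $C$ and a continuous function $\epsilon$ on $\Omega^2$, vanishing on the diagonal, such that*
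$$f(gx')\le Cf(gx),\qquad|f(gx')-f(gx)|\le\epsilon(x,x')f(gx)\qquad(g\in G,\ x,x'\in\Omega)$$
*whenever $f$ is harmonic or is a finite Green function $\mathcal G(\cdot,y)$. Moreover, $\mathcal G$ is finite everywhere or nowhere.*

*Proof.* By invariance take $g=1$. Let $\Omega'$ be the closed $r$-neighbourhood of $\Omega$. Irreducibility and compactness give $n_0$ and $c$ with
$$\sum_{n\le n_0}Q_n\ge c\quad\text{on }\Omega\times\Omega'.\tag{1}$$
Hence $Q_1(x',\cdot)\le C\sum_{n\le n_0}Q_n(x,\cdot)$. Likewise $|Q_1(x',\cdot)-Q_1(x,\cdot)|\le\epsilon(x,x')\sum_{n\le n_0}Q_n(x,\cdot)$.

Integrate these inequalities against $\sigma=f\,dw$ if $f$ is harmonic, and against $\sigma=\delta_y+f\,dw$ if $f=\mathcal G(\cdot,y)$. In both cases $Q_1\sigma=f$ and $Q_n\sigma\le f$, which gives the two bounds. The first bound is valid even for infinite values. Applying it in both variables proves the last assertion. ∎

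Suppose that $\mathcal G$ is finite. Lemma 1 gives $\mathcal G(o,(kzk',e))\asymp\mathcal G(o,zo)$. Two elements $z,z'\in Z$ are joined by $O(1+|\omega z-\omega z'|)$ bounded steps. Therefore
$$\mathcal G(o,x)\le Ce^{C|\kappa(x)-\kappa(y)|}\,\mathcal G(o,y).\tag{2}$$

**The eigenfunctions.** The formula $f(g,e)=e^{\langle\rho+s,\beta_{b_0}(g)\rangle}\psi(g^{-1}b_0,e)$ identifies $C(B\times E)$ with the space of continuous functions on $X$ satisfying
$$f(zux)=e^{\langle\rho+s,\omega z\rangle}f(x)\qquad(z\in Z,\ u\in U).\tag{3}$$
Thus $p$ induces a positive operator $\mathcal L_s$ on $C(B\times E)$, depending analytically on $s$. It is compact, by Arzelà–Ascoli applied to $\int p(x,y)f(y)\,dy$ for $x\in K\times E$. It is irreducible by (1).

By the Krein–Rutman theorem, its spectral radius $\lambda(s)$ is a simple eigenvalue with a positive eigenfunction $\psi_s$. Up to scalars, this is the only nonnegative eigenfunction. Both $\lambda(s)$ and $\psi_s$ are analytic in $s$ by perturbation theory. The cocycle identity gives
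$$h_{s,b}(gx)=e^{\langle\rho+s,\beta_b(g)\rangle}h_{s,g^{-1}b}(x),\qquad h_{s,b}(x)\asymp e^{\langle\rho+s,\beta_b(x)\rangle},\tag{4}$$
with constants uniform in $b$ and in bounded $s$.

**Lemma 2.** *The function $\log\lambda$ is convex and $W$-invariant, tends to infinity, and has a unique minimum. Also $\check\lambda(s)=\lambda(\iota s)$.*

*For $t>t_0$, the map $\theta\mapsto s(\theta)$ is a homeomorphism from the unit sphere onto $\{\lambda=t\}$. For each root $\alpha$, the numbers $\langle\alpha,s(\theta)\rangle$ and $\langle\alpha,\theta\rangle$ have the same sign or vanish together. Finally,*
$$N(v)-\langle s(\theta),v\rangle\ge c\,|v|\,\big|v/|v|-\theta\big|^2.\tag{5}$$

*Proof.* Since $\psi_s\asymp1$,
$$\lambda(s)=\lim_n\Big(\int\mathcal L_s^n1\,dm\,de\Big)^{1/n}=\lim_n\Big(\iiint p_n((1,e),(g,e'))\,\varphi_s(g)\,dg\,de\,de'\Big)^{1/n}.$$
Hölder's inequality gives convexity, and (G2) gives the symmetries.

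Let $V\subset X$ be compact of positive measure, and let $z\in Z$. If $\lambda(s)\le t$, then $f=h_{s,b_0}$ satisfies $Qf\le f$. By (1), $\int_{zV}f\le C_z\int_Vf$, with $C_z$ independent of $s$. This says that $e^{\langle\rho+s,\omega z\rangle}\le C_z$. Hence $D=\{\lambda\le t\}$ is compact.

If $\lambda$ were constant on a segment, it would be constant on a line by analyticity, contradicting compactness. So the minimum is unique, and for $t>t_0$ the body $D$ is smooth and strictly convex.

The map $s(\cdot)$ is the inverse of the Gauss map of $D$, hence a $W$-equivariant homeomorphism. In particular, $r_\alpha$ fixes $\theta$ if and only if it fixes $s(\theta)$. The inequality $\langle s(\theta)-r_\alpha s(\theta),\theta\rangle\ge0$ gives the assertion about signs.

For a uniform $\delta>0$, the body $D$ contains the ball of radius $\delta$ centred at $s(\theta)-\delta\theta$. Hence $N(v)\ge\langle s(\theta),v\rangle+\delta(|v|-\langle\theta,v\rangle)$, which is (5). ∎

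**Lemma 3.** *Let $s\in\mathfrak a^+$. Then $h_{s,b}(x)\le Ce^{\langle\rho+s,\kappa(x)\rangle}$. If $z\in Z^+$, $k\in K$, and $d_\alpha(b,kb_0)>0$ for some $\alpha$ with $\langle\alpha,\omega z\rangle>0$, then*
$$e^{-n\langle\rho+s,\omega z\rangle}h_{s,b}(kz^no)\to0.$$
*Distinct pairs $(s,b)\in\mathfrak a^+\times B$ give non-proportional functions.*

*Proof.* Modulo a $W$-invariant vector, $\rho+s$ is a combination of all the $\chi_\alpha$ with positive coefficients. So the first two claims follow from (4) and (G3). The growth $\sup_kh_{s,b}(kzo)\asymp e^{\langle\rho+s,\omega z\rangle}$ on $Z^+$ determines $s$. The second claim, for regular $z$, then determines $b$. ∎

**Finiteness for $t\ge t_0$.** Choose $s\in\mathfrak a^+$ with $\lambda(s)=t$. By Lemma 3 there are distinct harmonic functions $h,h'$ with $h(o)=h'(o)=1$. The function $f=\min(h,h')$ satisfies $Qf\le f$. It is not harmonic: otherwise $h-f$ and $h'-f$ would be harmonic and vanish at $o$, hence everywhere. Since $\int\mathcal G(x,y)(f-Qf)(y)\,dy\le f(x)$, the Green function is finite.

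**Integral representation.** Assume now only that $\mathcal G$ is finite. By Lemma 1, the harmonic functions with $h(o)=1$ form a compact metrizable convex set, which contains the Martin boundary.

The cone of harmonic functions is a lattice, with $h\wedge h'=\lim Q^n\min(h,h')$. By Choquet's theorem [Ph], each harmonic function is therefore represented by a unique measure on the normalized minimal functions. This correspondence is linear and preserves order.

Each normalized harmonic $h$ is also the barycentre of a probability on the Martin boundary. Indeed, $f_n=\min(h,n\mathcal G(\cdot,o))$ satisfies $Qf_n\le f_n$ and $Q^if_n\to0$ as $i\to\infty$. Hence
$$Qf_n=\int\mathcal K_y\;\mathcal G(o,y)(f_n-Qf_n)(y)\,dy.$$
On each compact set $f_n=Qf_n=h$ for large $n$, so a weak limit of these measures gives the claim. In particular, normalized minimal functions lie in the Martin boundary.

**Lemma 4.** *Every minimal function is proportional to some $h_{s,b}$ with $s\in\mathfrak a^+$ and $\lambda(s)=t$. In particular, finiteness of $\mathcal G$ implies $t\ge t_0$.*

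*Proof.* Write the function as $h=\lim\mathcal K_{y_n}$, where $y_n=k_nz_nx_n$, $k_n\to k$ in $K$, $z_n\in Z^+$ and $x_n\in K\times E$. Then
$$f(x):=h(kx)=\lim\frac{\mathcal G(x,z_nx_n)}{\mathcal G(o,y_n)}$$
is minimal. For $g\in P$, the distance $d(g^{-1}z_nx_n,z_nx_n)$ is bounded by (G1). Lemma 1 gives $f(gx)\le C_gf(x)$, so $f(gx)=\chi(g)f(x)$ for a positive continuous character $\chi$ of $P$.

This character is trivial on the compact group $\ker\omega$. It is trivial on $U$, which is contracted by conjugation. So $f$ satisfies (3) for some $s$ and is proportional to $h_{s,b_0}$.

Suppose that $\langle s,\alpha\rangle<0$ for some $\alpha\in\Pi$. By (G5), $\int h_{r_\alpha s,b_0}(n_\alpha ux)\,du$ is harmonic and satisfies (3), so it is a multiple of $f$. By minimality and continuity in $u$, the function $h_{r_\alpha s,b_0}(n_\alpha x)$ is a multiple of $f$. But its exponent under $Z$ is $r_\alpha\rho+s\ne\rho+s$, a contradiction. ∎

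We may thus write every harmonic function as $f=\int h_{s,b}\,d\nu_f(s,b)$, with a unique measure $\nu_f$ carried by the parameters of minimal functions.

## 4. The direction of a Martin limit

In this section $t>t_0$. Put $X_R=\{|x|\le R\}$ and $S_R=\{R-r\le|x|\le R\}$, where $R$ is always large.

### 4.1 A rough estimate

**Lemma 5.** *For every positive harmonic $h$ we have $\mathcal G(x,y)h(y)\le Ch(x)$, with $C$ independent of $h$.*

*Proof.* Consider the *$h$-chain*, with transition density $Q_1(x,w)h(w)/h(x)$. Its expected number of visits to $V=\{w:d(w,y)\le1\}$ at positive times is
$$h(x)^{-1}\int_V\mathcal G(x,w)h(w)\,dw.$$
For $x\in V$ this is uniformly bounded, by Lemma 1 and invariance. The Markov property at the first visit extends the bound to all $x$. By Lemma 1 again, the integral is at least $c\,\mathcal G(x,y)h(y)$. ∎

The proof also shows that the $h$-chain leaves every compact set. Taking $h=h_{s(\hat y),\xi(y)}$ gives
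$$\mathcal G(o,y)\le Ce^{-\langle\rho,\kappa(y)\rangle-N(\kappa(y))}.\tag{6}$$
Averaging over left translations by $K$ and using (G2), we also get
$$\int_{X_R}e^{\langle\rho,\beta_b(x)-\kappa(x)\rangle}dx\le CR^C.\tag{7}$$

For a unit vector $\theta\in\mathfrak a^+$ and $b\in B$, define
$$\mu_{\theta,b}(dx)=\mathcal G(o,x)h_{s(\theta),b}(x)\,dx,\qquad\delta_{\theta,b}(x)=N(\kappa(x))-\langle s(\theta),\beta_b(x)\rangle.$$
By (4), (6) and (7), uniformly in $\theta$ and $b$,
$$\mu_{\theta,b}\{x\in X_R:\delta_{\theta,b}(x)\ge T\}\le CR^Ce^{-T}.\tag{8}$$

Modulo a $W$-invariant vector, write $s(\theta)=\sum_\alpha s_\alpha(\theta)\chi_\alpha$. By Lemma 2, the coefficient $s_\alpha(\theta)$ is continuous and nonnegative, and it is positive when $\langle\alpha,\theta\rangle>0$. By (5) and (G3),
$$\delta_{\theta,b}(x)\ge c\,|x|\,|\hat x-\theta|^2+\sum_\alpha s_\alpha(\theta)\langle\chi_\alpha,\kappa(x)-\beta_b(x)\rangle,\tag{9}$$
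and every term on the right is nonnegative.

**Proposition 6.** *Uniformly on $X$,*
$$\log\mathcal G(o,y)=-\langle\rho,\kappa(y)\rangle-N(\kappa(y))+O(1+|y|^{2/3}).$$

*Proof.* Only the lower bound remains, and we may assume that $R=|y|$ is large. Put $\theta=\hat y$, $s=s(\theta)$ and $h=h_{s,b}$, for any $b$.

The $h$-chain from $o$ visits $S_R$ almost surely, so $\mu_{\theta,b}(S_R)\ge h(o)\ge c$. By (8), the set $S'=\{x\in S_R:\delta_{\theta,b}(x)<R^{1/3}\}$ has $\mu_{\theta,b}$-measure at least $c/2$.

By (9), $|\kappa(x)-\kappa(y)|\le CR^{2/3}$ on $S'$. For $x\in S'$, (2), (4) and (G3) therefore give
$$\mathcal G(o,x)h(x)\le e^{CR^{2/3}}\,\mathcal G(o,y)\,e^{\langle\rho+s,\kappa(y)\rangle}\,e^{\langle\rho,\beta_b(x)-\kappa(x)\rangle}.$$
Integrate over $S'$, and use (7) and $\langle s,\kappa(y)\rangle=N(\kappa(y))$. ∎

We record another consequence of (9). Given $\eta>0$, for $R\ge R_0(\eta)$ the conditions $x\in S_R$ and $\delta_{\theta,b}(x)\le R^{3/4}$ imply
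$$|\hat x-\theta|\le CR^{-1/8},\qquad d_\alpha(\xi(x),b)\le R^{-1/8}\ \text{ whenever }\langle\alpha,\theta\rangle\ge\eta.\tag{10}$$
The first bound is immediate. For the second, $s_\alpha(\theta)$ is bounded below in terms of $\eta$, so $\langle\chi_\alpha,\kappa(x)-\beta_b(x)\rangle=O_\eta(R^{3/4})$. Also $\langle\alpha,\kappa(x)\rangle\ge\eta R/2$. Now apply (G3).

### 4.2 Last exits

Let $H_R(x,y)\le\mathcal G(x,y)$ be the total weight of the paths of positive length from $x$ to $y$ whose intermediate points all lie outside $X_R$. For $|y|>R$ put
$$\mathcal E_{R,y}(dx)=\mathbf 1_{X_R}(x)\,\frac{\mathcal G(o,x)H_R(x,y)}{\mathcal G(o,y)}\,dx.$$
Cutting a path from $o$ to $y$ at its last visit to $X_R$ shows that this is a probability measure, carried by $S_R$.

If $x\in X_R$ and $|y|>2R$, cutting at the last visit to $X_{2R}$ gives $H_R(x,y)=\int_{S_{2R}}H_R(x,w)H_{2R}(w,y)\,dw$. Hence
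$$\mathcal E_{R,y}=\int\mathcal E_{R,w}\;\mathcal E_{2R,y}(dw).\tag{11}$$

For a continuous function $f$, put
$$\mathcal E_R[f](dx)=\mathbf 1_{X_R}(x)\,\mathcal G(o,x)\Big(f(x)-\int_{X_R}H_R(x,w)f(w)\,dw\Big)dx.$$
This is linear in $f$, and continuous from locally uniform convergence to total variation. Cutting at the first return to $X_R$ shows that $\mathcal E_R[\mathcal K_y]=\mathcal E_{R,y}$.

Taking limits and barycentres, we find that for every harmonic $f$ with $f(o)=1$,
$$\mathcal E_R[f]\text{ is a probability on }S_R,\qquad\mathcal E_R[f](dx)\le\mathcal G(o,x)f(x)\,dx.\tag{12}$$

**Proposition 7.** *Let $y_n\to\infty$ with $\hat y_n\to\theta$, and put $J=\{\alpha\in\Pi:\langle\alpha,\theta\rangle=0\}$. Suppose that $d_\alpha(\xi(y_n),b_0)\to0$ for $\alpha\notin J$, and that $\mathcal K_{y_n}\to f$. Then $\nu_f$ is carried by $\{s(\theta)\}\times B_J$.*

*Proof.* **One scale.** Let $R<|y|\le2R$ and $h=h_{s(\hat y),\xi(y)}$. Lemma 5 and Proposition 6 give
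$$\mathcal E_{R,y}(dx)\le C\,\frac{\mathcal G(o,x)h(x)}{\mathcal G(o,y)h(y)}\,dx\le e^{CR^{2/3}}\mu_{\hat y,\xi(y)}(dx).$$
By (8), for large $R$,
$$\mathcal E_{R,y}\{x:\delta_{\hat y,\xi(y)}(x)>R^{3/4}\}\le1/R.\tag{13}$$

**All scales.** Choose $\eta>0$ with $\langle\alpha,\theta\rangle\ge3\eta$ for all $\alpha\notin J$. Fix a large integer $i_0$. For large $n$, define $l\ge i_0$ by $2^l<|y_n|\le2^{l+1}$.

Put $x_{l+1}=y_n$, and successively draw $x_i$ with law $\mathcal E_{2^i,x_{i+1}}$ for $i=l,\dots,i_0$. By (11), the law of $x_{i_0}$ is $\mathcal E_{2^{i_0},y_n}$. By (13), with probability at least $1-2^{1-i_0}$,
$$\delta_{\hat x_{i+1},\xi(x_{i+1})}(x_i)\le2^{3i/4}\qquad\text{for all }i_0\le i\le l.$$

On this event, (10) gives $|\hat x_i-\hat x_{i+1}|\le C2^{-i/8}$. These errors are summable. So, for large $i_0$ and $n$, we have $\langle\alpha,\hat x_i\rangle\ge\eta$ for all $i$ and all $\alpha\notin J$. The second part of (10) then applies at every step. Summing gives
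$$|\hat x_{i_0}-\hat y_n|+\sum_{\alpha\notin J}d_\alpha(\xi(x_{i_0}),\xi(y_n))\le C2^{-i_0/8}.$$

For a unit vector $\theta'\in\mathfrak a^+$, a flag $b'$ and $\varepsilon>0$, define
$$O_\varepsilon(\theta',b')=\{x:\ |\hat x-\theta'|<\varepsilon,\ \ d_\alpha(\xi(x),b')<\varepsilon\text{ whenever }\langle\alpha,\theta'\rangle>0\}.$$
Letting $n\to\infty$ and then $i_0\to\infty$, we obtain
$$\lim_{i\to\infty}\mathcal E_{2^i}[f]\big(O_\varepsilon(\theta,b_0)\big)=1\qquad\text{for every }\varepsilon>0.\tag{14}$$

**Minimal components.** Let $h'$ be the function $h_{s(\theta'),b'}$, normalized at $o$. By (12), (8) and (10), $\mathcal E_R[h'](O_\varepsilon(\theta',b'))\to1$ for every $\varepsilon$.

If $\theta'\ne\theta$ or $b'\notin B_J$, the sets $O_\varepsilon(\theta',b')$ and $O_\varepsilon(\theta,b_0)$ are disjoint for small $\varepsilon$. Then $\mathcal E_{2^i}[h'](O_\varepsilon(\theta,b_0))\to0$. For each fixed $\varepsilon$, the parameters with this last property form a $\nu_f$-null set, by linearity, (14) and dominated convergence. Taking the union over $\varepsilon=1,\frac12,\frac13,\dots$ proves the proposition. ∎

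**Consequence.** *For every $t\ge t_0$, all the functions $h_{s,b}$ with $s\in\mathfrak a^+$ and $\lambda(s)=t$ are minimal.*

Indeed, for each such $s$ at least one of them is minimal. This follows from Proposition 7 if $t>t_0$, and from Lemma 4 if $t=t_0$. The others are its $K$-translates.

## 5. Proof of Theorem A

Let $t\ge t_0$. Fix $I$, $(a_n)$ and $\theta$ as in the definition of a fundamental sequence. Put $s=s(\theta)$ and $J=\{\alpha\in\Pi:\langle\alpha,s\rangle=0\}$. Then $I\subset J$.

The inclusion may be strict. For example, $J=\Pi$ when $t=t_0$, because $s_0$ is $W$-invariant. The next proposition passes from $J$ to $I$.

**Proposition 8.** *For fixed $y\in X$, every limit point $f$ of $\mathcal K_{a_ny}$ has $\nu_f$ carried by $\{s\}\times B_I$.*

*Proof.* First, $\nu_f$ is carried by $\{s\}\times B_J$. For $t=t_0$ this is Lemma 4. For $t>t_0$, both $\kappa(a_ny)$ and $\beta_{b_0}(a_ny)$ equal $\omega a_n+O(1)$. By (G3), Proposition 7 then applies.

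For $u\in U_I$ we have
$$\mathcal G(ux,a_ny)=\mathcal G\big(x,a_n(a_n^{-1}u^{-1}a_n)y\big),\qquad a_n^{-1}u^{-1}a_n\to1.$$
Thus $f$ is $U_I$-invariant, by Lemma 1.

Fix $a\in A_I$ with $\langle\alpha,\omega a\rangle>0$ for all $\alpha\notin I$. Put $\Lambda=e^{\langle\rho+s,\omega a\rangle}$, and define $Th(x)=\Lambda h(a^{-1}x)$. We claim that
$$T^nf(o)\le C(1+|n|)^C\qquad(n\in\mathbb Z).\tag{15}$$
For $n\le0$ this follows from Lemma 3.

Let $n>0$. For $k$ in a small neighbourhood of $1$, write $k=u\ell\bar u\in U_IL_IU_I^-$ with bounded factors. By Lemma 1,
$$f(ka^{-n}o)=f\big(a^{-n}\ell\,(a^n\bar ua^{-n})\,o\big)\asymp f(a^{-n}o),$$
uniformly in $n$ and $k$. This neighbourhood meets $K_J$ in a set of positive measure. Since $\nu_f$ is carried by $\{s\}\times B_J$, it follows that
$$f(a^{-n}o)\le C\int_{K_J}f(ka^{-n}o)\,dk\le C\int_{B_J}e^{\langle\rho+s,\beta_b(a^{-n})\rangle}dm_J(b).$$
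The vector $\rho+s-\rho_J$ is $W_J$-invariant. By (G4), and (G2) for $L_J$, the last integral equals
$$e^{-n\langle\rho+s-\rho_J,\omega a\rangle}\varphi_0^{L_J}(a^n)\le C(1+n)^C\Lambda^{-n}.$$
This proves (15).

The $U_I$-invariant harmonic functions form a closed cone with compact base, preserved by $T$. Every $h$ in this cone satisfies $Th\le Ch$. Indeed, write $x=u\ell x_0$ with $u\in U_I$, $\ell\in L_I$ and $x_0\in K\times E$. Then
$$h(a^{-1}x)=h(\ell a^{-1}x_0)\le Ch(\ell x_0)=Ch(x).$$
So the extremal elements of this cone are eigenfunctions of $T$. Decomposing $f$ into extremal elements gives a probability $\pi$ on $(0,\infty)$ such that
$$T^nf(o)=\int\tau^n\,d\pi(\tau)\qquad(n\in\mathbb Z).$$
By (15), $\pi=\delta_1$. Hence, for all $n\ge0$,
$$f(o)=\int\Lambda^{-n}h_{s,b}(a^no)\,d\nu_f.$$
For $b\in B_I$ the integrand equals $h_{s,b}(o)$, by (4). For $b\notin B_I$ it tends to zero boundedly, by Lemma 3. So the complement of $B_I$ is null. ∎

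**The two-sided limit.** By Lemma 1, the functions $\mathcal G(x,a_ny)/\mathcal G(o,a_no)$ form a relatively compact family in $C(X\times X)$. Let $F$ be a limit point. It is harmonic in $x$, and harmonic for $\check p$ in $y$. Since $L_I$ commutes with $a_n$,
$$F(\ell x,\ell y)=F(x,y)\qquad(\ell\in L_I).\tag{16}$$
It suffices to show that $F$ is proportional to $\Phi_{I,s}$. Locally uniform convergence then allows us to insert $g_n$ and $g_n'$.

**Step 1: a double representation.** By Proposition 8,
$$F(\cdot,y)=\int_{B_I}h_{s,b}\,d\nu_y(b)$$
for a unique measure $\nu_y$.

Let $\dot w_0\in K$ represent $w_0$. Apply Proposition 8 to $\check p$ and the sequence $\dot w_0^{-1}a_n^{-1}\dot w_0\in A_{\iota I}$. Its direction is $\iota\theta$, and the corresponding parameter for $\check p$ is $\iota s$, by Lemma 2. So the representing measure of $F(o,\cdot)$ is carried by $\{\iota s\}\times\dot w_0B_{\iota I}=\{\iota s\}\times B_I^-$.

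For $0\le\phi\in C(B_I)$, consider the function $y\mapsto\nu_y(\phi)$. It is continuous, because Lemma 1 and preservation of order give $(1-\epsilon)\nu_y\le\nu_{y'}\le(1+\epsilon)\nu_y$ for $y'$ near $y$. It is harmonic for $\check p$, by uniqueness of representing measures. It is at most $CF(o,y)$. Hence
$$\nu_y(\phi)=\int_{B_I}\check h_{\iota s,jb'}(y)\,dM_\phi(b')$$
for a unique measure $M_\phi$, which is additive in $\phi$.

A positive bilinear form on $C(B_I)\times C(B_I)$ is given by a unique positive measure on $B_I\times B_I$ [BCR, Ch. 2, §1]. Applying this to $(\phi,\phi')\mapsto M_\phi(\phi')$, we obtain a unique measure $M$ such that
$$F(x,y)=\int_{B_I\times B_I}h_{s,b}(x)\,\check h_{\iota s,jb'}(y)\,dM(b,b').\tag{17}$$

**Step 2: $M$ is diagonal.** For $\ell\in L_I$ and $b'\in B_I$, the Iwasawa decomposition of $L_I$ gives $\beta_{jb'}(\ell)=(w_Iw_0)^{-1}\beta_{b'}(\ell)$.

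Write $\rho+s=\rho_I+\tau$, so that $\tau$ is $W_I$-invariant. Then $w_Iw_0(\rho+\iota s)=\rho_I-\tau$. By (G4),
$$\langle\rho+s,\beta_b(\ell)\rangle+\langle\rho+\iota s,\beta_{jb'}(\ell)\rangle=\langle\rho_I,\beta_b(\ell)+\beta_{b'}(\ell)\rangle.$$
Put $e_\ell(b)=e^{\langle\rho_I,\beta_b(\ell)\rangle}$. By (4), (16) and uniqueness in (17),
$$(\ell^{-1})_*\big(e_\ell(b)\,e_\ell(b')\,M\big)=M.\tag{18}$$

Scale $M$ to have mass one. Taking $\ell\in K_I$ shows that both marginals of $M$ equal $m_I$. For any $\ell\in L_I$, taking total masses in (18) gives $\int e_\ell(b)e_\ell(b')\,dM=1$. Also $\int e_\ell^2\,dm_I=1$, by (G2) for $L_I$. Therefore
$$\int\big(e_\ell(b)-e_\ell(b')\big)^2dM=1-2+1=0.$$
So $e_\ell(b)=e_\ell(b')$ for all $\ell\in L_I$ and all $(b,b')\in\operatorname{supp}M$.

By (G4), this implies $\langle\rho,\beta_b(\ell)\rangle=\langle\rho,\beta_{b'}(\ell)\rangle$. Write $b=kb_0$ with $k\in K_I$, and take $\ell=kz^n$ with $z\in Z^+$ regular. Then $\langle\rho,\kappa(\ell)-\beta_{b'}(\ell)\rangle=0$, so $\kappa(\ell)=\beta_{b'}(\ell)$. Letting $n\to\infty$ in (G3) gives $d_\alpha(b,b')=0$ for every $\alpha$. Hence $b=b'$.

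Thus $M$ is the image of $m_I$ on the diagonal, and $F$ is proportional to $\Phi_{I,s}$. This proves Theorem A. ∎

## 6. The compactifications

**Proof of Theorem B.** A sequence $(\gamma_n,e_n)\to\infty$ in $X$ has a subsequence along which $\gamma_n$ is fundamental and $e_n$ converges. So Theorem A gives exactly the stated list of limits.

The representing measure of $\Phi_{I,s}(g^{-1}\cdot,y)$ has support $\{s\}\times gB_I$. This set determines $s$, $I$ and $gP_I$. It is a single point exactly when $I=\emptyset$.

If $g^{-1}g_1=u\ell\in U_IL_I$, then $U_I$-invariance and (16) give
$$\Phi_{I,s}(g_1^{-1}x,y_1)=\Phi_{I,s}(g^{-1}x,\ell y_1).$$
The criterion for equality now follows from uniqueness of representing measures. ∎

**Proof of Theorem C.** All the compactifications involved are metrizable, and every divergent sequence has a fundamental subsequence. So it suffices to compare when two fundamental sequences have the same limit.

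(1) The limit in Theorem A determines $s$. It also determines the support $(g,g')\cdot\operatorname{graph}(j)\subset B\times B$ of its double representing measure. This support determines $I$ and the coset $(g,g')H_I$, where
$$H_I=\{(u\ell,\bar u\ell')\in P_I\times P_I^-:\ \ell^{-1}\ell'\text{ acts trivially on }B_I\}.$$

Conversely, $H_I$ preserves $\Phi_{I,s}$ up to scalars. Indeed, $\Phi_{I,s}$ is invariant under $U_I\times U_I^-$ and under the diagonal copy of $L_I$. If $\ell$ acts trivially on $B_I$, then $e_\ell^2=d\ell_*m_I/dm_I=1$. By (4) and (G4), the pair $(\ell,1)$ then multiplies $\Phi_{I,s}$ by a constant.

So the limits are classified by $(I,(g,g')H_I)$ if $t=t_0$, and by these data together with $\theta$ if $t>t_0$. This classification does not involve $p$.

For split adjoint $\mathbf G$, the kernel of the action of $L_I$ on $B_I$ is the centre of $L_I$. In the wonderful compactification, $a_n$ converges to the base point of the orbit indexed by $I$, and the stabilizer of that point is exactly $H_I$ [DP, S]. Since $\kappa(\gamma_n)=\omega a_n+O(1)$, part 1 follows.

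(2) In $G/K$ it suffices to consider sequences $g_na_nK$. The integral $\int_K\check h_{\iota s,b}(ko)\,dk$ is independent of $b$. So the limit is proportional to
$$\int_{B_I}h_{s,b}(g^{-1}x)\,dm_I(b).$$
This function determines $s$, $I$ and $gP_I$. Replacing $g$ by $gu\ell$, with $u\ell\in U_IL_I$, replaces $m_I$ by a multiple of $e_\ell\,m_I$.

Write $\ell=kzk'$ in the Cartan decomposition of $L_I$. The maximum and minimum of $e_\ell$ are $e^{\pm\langle\rho_I,\omega z\rangle}$. So $e_\ell$ is constant exactly when $\omega z\perp I$. This means that $\ell$ fixes the base point $o_I$ of the reduced building or symmetric space of $L_I$.

The boundary of the maximal Satake compactification is the disjoint union of these reduced spaces, one for each proper parabolic subgroup, and $g_na_nK$ converges there to $go_I$ [GJT, RTW]. Thus the two equivalence relations agree for $t=t_0$. The visual limit is $g\theta$, and it depends only on $gP_I$ and $\theta$. This gives the case $t>t_0$. ∎

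**Proof of Corollary D.** Choose $\delta$ less than half the injectivity radius, and so small that all $2\delta$-balls have first Dirichlet eigenvalue greater than $\zeta_0+1$. Let $\chi$ be a smooth probability density that is positive exactly on $(\delta/2,\delta)$.

Run the diffusion $(Y_u)$ generated by $\Delta$. Stop it at successive times $T_n$, each time on leaving the ball about the previous stopping point whose radius is drawn independently with density $\chi$. The manifold is stochastically complete, so $T_n\to\infty$. For $\zeta<\zeta_0+1$ put
$$p^\zeta(x,y)\,dy=\mathbb E_x[e^{\zeta T_1};\,Y_{T_1}\in dy],\qquad g^0(x,y)\,dy=\mathbb E_x\int_0^{T_1}e^{\zeta u}\mathbf 1(Y_u\in dy)\,du.$$

The kernel $p^\zeta(x,y)$ is $\chi(\operatorname{dist}(x,y))$ times the Poisson kernel of the ball of radius $\operatorname{dist}(x,y)$ about $x$. By elliptic regularity it satisfies our hypotheses. The function $g^0(\cdot,y)$ is integrable with compact support, being dominated by the Green function of the $2\delta$-ball about $y$.

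Let $\mathcal G$ be the Green function of $p^\zeta$ at $t=1$. By the strong Markov property, the Green function of $-\Delta-\zeta$ is
$$g^0(x,y)+\int\mathcal G(x,w)\,g^0(w,y)\,dw.$$
So the limit formula holds with the functions $h_{s,b}$ of $p^\zeta$, and with $\check h(y)$ replaced by $\int\check h(w)g^0(w,y)\,dw$. The convergence is locally uniform by the elliptic Harnack inequality. The proof of Theorem B is unchanged.

Finally, $t_0(p^\zeta)$ is continuous and strictly increasing in $\zeta$. This is because ratios of the Poisson kernels have these properties uniformly, by cocompactness. The Green function is finite for $\zeta<\zeta_0$ and infinite for $\zeta>\zeta_0$. Hence $t_0(p^\zeta)=1$ exactly at $\zeta=\zeta_0$. ∎

## 7. The polyhedral compactification does not suffice

Let $G=\mathrm{SL}_3(\mathbb F)$, with residue field of size $q$. Consider the symmetric walk on chambers that gives weight $u_i>0$ to each $i$-adjacent chamber, where $u_1=u_2\ne u_0$. Take $t=t_0$, so that $s=0$.

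Relative to a flag $b$, say that a panel of a chamber *faces* $b$ if one crosses it when moving from the chamber towards $b$. There are six classes of chambers. In class $\mathsf A_i$, only the $i$-panel faces $b$. In class $\mathsf B_i$, only the $i$-panel does not.

Let $l_b(c)$ be the signed number of walls crossed towards $b$, after retraction from $b$ onto an apartment. Up to a constant, $h_{0,b}(c)$ equals $q^{l_b(c)/2}$ times a number $x_i$ on class $\mathsf A_i$, or $y_i$ on class $\mathsf B_i$. For $\{i,j,k\}=\{0,1,2\}$, harmonicity reads
$$t_0x_i=(q-1)u_ix_i+\sqrt q\,(u_iy_i+u_jy_k+u_ky_j),$$
$$t_0y_i=(q-1)(u_j+u_k)y_i+\sqrt q\,(u_ix_i+u_jx_k+u_kx_j).$$
Uniqueness of the positive solution up to scalars gives $x_1=x_2$ and $y_1=y_2$.

Let $I=\{\alpha\}$, $b_1=w_0b_0$ and $b_2=r_\alpha b_1$. Both flags lie in $B_I^-$. A chamber $c$ of the standard apartment of class $\mathsf A_i$ for $b_1$ has class $\mathsf B_k$ for $b_2$, with $k\ne i$.

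Let $v$ be the fundamental coweight orthogonal to $\alpha$. Translation by $v$ permutes types cyclically and preserves $l_{b_1}-l_{b_2}$. Up to order and a common factor, the values of $h_{0,b_1}/h_{0,b_2}$ at $c$, $c+v$ and $c+2v$ are therefore
$$x_0/y_1,\qquad x_1/y_1,\qquad x_1/y_0.$$
If these were equal, all the $x_i$ would agree and all the $y_i$ would agree. The first equation would then force $u_0=u_1$.

By Theorem B, the sequences $a_nc$, $a_n(c+v)$ and $a_n(c+2v)$, with $a_n\in A_I$ as above, do not all have the same Martin limit. Their barycentres have the same $\alpha$-coordinate, so they do have the same limit in the polyhedral compactification [We, §2].

## References

[A] A. Ancona, *Negatively curved manifolds, elliptic operators, and the Martin boundary*, Ann. of Math. 125 (1987).

[AJ] J.-Ph. Anker, L. Ji, *Heat kernel and Green function estimates on noncompact symmetric spaces*, Geom. Funct. Anal. 9 (1999).

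[BCR] C. Berg, J. P. R. Christensen, P. Ressel, *Harmonic Analysis on Semigroups*, Springer, 1984.

[BQ] Y. Benoist, J.-F. Quint, *Random Walks on Reductive Groups*, Springer, 2016.

[DP] C. De Concini, C. Procesi, *Complete symmetric varieties*, Lecture Notes in Math. 996 (1983).

[F] H. Furstenberg, *Translation-invariant cones of functions on semi-simple Lie groups*, Bull. Amer. Math. Soc. 71 (1965).

[GJT] Y. Guivarc'h, L. Ji, J. C. Taylor, *Compactifications of Symmetric Spaces*, Birkhäuser, 1998.

[Go] S. Gouëzel, *Local limit theorem for symmetric random walks in Gromov-hyperbolic groups*, J. Amer. Math. Soc. 27 (2014).

[I] I. Ignatiouk-Robert, *Martin boundary of a killed random walk on a half-space*, arXiv:math/0606439.

[Kn] A. Knapp, *Representation Theory of Semisimple Groups*, Princeton, 1986.

[M] I. G. Macdonald, *Spherical Functions on a Group of p-adic Type*, Ramanujan Institute, 1971.

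[N] C. M. Newman, *A surface view of first-passage percolation*, Proc. ICM Zürich, 1994.

[NS] P. Ney, F. Spitzer, *The Martin boundary for random walk*, Trans. Amer. Math. Soc. 121 (1966).

[Ph] R. Phelps, *Lectures on Choquet's Theorem*, 2nd ed., Springer, 2001.

[PW] M. Picardello, W. Woess, *Martin boundaries of Cartesian products of Markov chains*, Nagoya Math. J. 128 (1992).

[RT] B. Rémy, B. Trojan, *Martin compactifications of affine buildings*, J. Eur. Math. Soc. 28 (2026), 1979–2066.

[RTW] B. Rémy, A. Thuillier, A. Werner, *Bruhat–Tits theory from Berkovich's point of view I*, Ann. Sci. Éc. Norm. Supér. 43 (2010).

[S] E. Strickland, *A vanishing theorem for group compactifications*, Math. Ann. 277 (1987).

[T] B. Trojan, *Asymptotic behavior of heat kernels and Green functions on affine buildings*, arXiv:1310.2288.

[Wa] J.-L. Waldspurger, *La formule de Plancherel pour les groupes p-adiques, d'après Harish-Chandra*, J. Inst. Math. Jussieu 2 (2003).

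[We] A. Werner, *Compactifications of Bruhat–Tits buildings associated to linear representations*, Proc. London Math. Soc. 95 (2007).
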